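\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ed}{\operatorname{Ed}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{A sharp spectral gap inequality on Wasserstein space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor, the nonlinear spectral gap of any
expanding Markov chain with respect to the Wasserstein space of a compact
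Riemannian manifold of dimension at least three. It follows that this space
does not contain flat tori with uniformly bounded distortion, and that some
$N$-point metric spaces need distortion $(\log N)^{3/4-o(1)}$ in $P_2(\R^3)$.
The results answer a question, and disprove a conjecture, of Andoni, Naor and
Neiman.
\end{abstract}

\maketitle

\section{Introduction}

For $p \ge 1$, the Wasserstein space $P_p(M)$ of a complete separable metric
space $(M,d)$ consists of the Borel probability measures with finite $p$-th
moment. Its metric $W_p$ is defined by letting $W_p(\mu,\nu)^p$ be the least
value of $\int d(z,w)^p \, d\sigma$ over the couplings $\sigma$ of $\mu$ and
$\nu$. The facts about optimal transport that we use are in \cite{Villani}.

When $M$ is a compact Riemannian manifold, $P_2(M)$ carries Otto's formal
Riemannian metric \cite{Otto}, whose connection and curvature were computed by
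Lott \cite{Lott}. The sectional curvature is an integral of the curvature of
$M$ plus a nonnegative term. Correspondingly, $P_2(M)$ has nonnegative
Alexandrov curvature whenever $M$ does \cite{LV,Sturm}; see \cite{Sturm26} for
recent work on its curvature. One would like to know whether curvature
accounts for the metric geometry of $P_2(M)$, or whether its distances obey
further laws.

Andoni, Naor and Neiman \cite{ANN} made this quantitative. Write $c_Y(X)$ for
the distortion of a metric space $X$ in a metric space $Y$, i.e.\ the infimum
of the numbers $D$ for which there are $\Phi : X \to Y$ and $s>0$ with
$s\, d_X(x,y) \le d_Y(\Phi(x),\Phi(y)) \le Ds\, d_X(x,y)$. They proved that for
$p>1$ and every finite metric space $(X,\rho)$,
\begin{equation} \label{snow}
c_{P_p(\R^3)}(X,\rho^{1/p}) = 1
\end{equation}
\cite[Theorem 1]{ANN}. They also showed that some $N$-point spaces have
distortion at least of order $\sqrt{\log N}$ in $P_2(\R^3)$. The obstruction is
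Ball's Markov type $2$ \cite{Ball}, which every space of nonnegative curvature
has \cite{Ohta}. They asked whether this lower bound is the truth, and more
generally whether every $N$-point metric space embeds in $P_p(\R^3)$ with
distortion $O((\log N)^{1-1/p})$ when $1<p\le 2$ \cite[Section 1.5]{ANN}. For
$p>2$, they conjectured that the exponent $1/p$ in (\ref{snow}) can be raised
to $1/2$ with bounded distortion \cite[Section 1.2]{ANN}. Zolotov
\cite{Zolotov} proved that it cannot be raised above $1/2$.

We prove an inequality on Wasserstein space that comes from the finite
dimensionality of $M$, and does not follow from any curvature bound. Let $X$
be a finite set with at least two points and let $\pi$ be a positive
probability vector on $X$. Let $A$ be a stochastic matrix with
$\pi_x A_{xy} = \pi_y A_{yx}$, i.e.\ a reversible Markov chain. Its spectral
gap is $1-\lambda_2$, where $\lambda_2$ is the second largest eigenvalue. For
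a function $K$ on $X \times X$, the averages over pairs and over edges are
\[
\Av K = \sum_{x,y} \pi_x \pi_y K(x,y), \qquad
\Ed K = \sum_{x,y} \pi_x A_{xy} K(x,y).
\]
Let $\Gamma(A)$ be the least number such that
\begin{equation} \label{gamma}
\Av \rho \le \Gamma(A) \Ed \rho
\quad \text{for every pseudometric $\rho$ on $X$.}
\end{equation}
This is the least congestion with which the uniform multicommodity flow can be
routed in the chain \cite{LR,LLR}. Recall that $M$ is doubling if every ball is
covered by a bounded number of balls of half the radius. Compact Riemannian
manifolds and $\R^n$ are examples.

\begin{theorem} \label{main}
Let $M$ be doubling, let $p>1$ and let $\delta>0$. There is a constant $C$,
depending only on $p$, $\delta$ and the doubling constant, such that for every
reversible chain $(X,\pi,A)$ with spectral gap at least $\delta$ and every
family $\{\mu_x\}_{x \in X}$ in $P_p(M)$,
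\begin{equation} \label{ineq}
\Av W_p(\mu_x,\mu_y)^p \le C \, \Gamma(A) \, \Ed W_p(\mu_x,\mu_y)^p .
\end{equation}
If $M$ is a Riemannian manifold of dimension at least three then, for every
such chain, $C\,\Gamma(A)$ cannot be replaced by a number less than
$\Gamma(A)$.
\end{theorem}

Thus on an expanding chain, the $p$-th power of $W_p$ behaves as though it
satisfied the triangle inequality. In the language of \cite{MN}, the theorem
computes the nonlinear spectral gap of $A$ with respect to $W_p^p$. Flat
manifolds of large dimension violate (\ref{ineq}), and this has the following
consequence.

\begin{theorem} \label{tori}
Let $M$ be doubling and let $p>1$. There is a $c>0$ such that for arbitrarily
large $k$, some $k$-dimensional flat torus $T$ satisfies
\[
c_{P_p(M)}(T) \ge c \, k^{\frac12 (1-\frac1p)} .
\]
The same holds with $P_p(\R^{2k})$ in place of $T$.
\end{theorem}

In particular, $P_2(\ell_2)$ has no bi-Lipschitz embedding into the Wasserstein
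space of any compact Riemannian manifold. The next theorem answers the question
of \cite{ANN} in the negative, for all $p \in (1,2]$.

\begin{theorem} \label{dist}
Let $M$ be a compact Riemannian manifold or $\R^n$, and let $1<p\le 2$. There
is a $c>0$ such that for arbitrarily large $N$, some $N$-point metric space $G$
satisfies
\[
c_{P_p(M)}(G) \ge c \left( \frac{\log N}{\log \log N} \right)^{\frac32 (1-\frac1p)} .
\]
If $\dim M \ge 3$ then the right-hand side is the true order of the distortion
of these spaces $G$.
\end{theorem}

For $p=2$ the exponent is $3/4$. We do not know whether these examples are the
worst ones; the general upper bound that we know for $p=2$ is still Bourgain's
$O(\log N)$ \cite{Bourgain}. Finally, the conjecture for $p>2$ is false.

\begin{theorem} \label{flake}
Let $M$ be doubling, let $p>1$ and let $\frac1p \le \alpha \le 1$. If
$(X,d_X)$ ranges over a family of $3$-regular expander graphs, with $N=|X|$,
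then
\[
c_{P_p(M)}(X,d_X^\alpha) \ge c \, (\log N)^{\alpha - \frac1p},
\]
where $c>0$ is independent of $N$. If $M$ is a Riemannian manifold of dimension
at least three then this is the true order. Hence the exponent in (\ref{snow})
is optimal for every $p>1$.
\end{theorem}

We outline the proof of Theorem \ref{main} for $p=2$. The functions
$F_\phi(\mu) = \int \phi \, d\mu$ are used in \cite{Lott} as coordinates on
Wasserstein space. By the formulas there for the gradient and the connection,
the gradient of $F_\phi$ at $\mu$ has norm $\|\nabla \phi\|_{L^2(\mu)}$, and
its Hessian is bounded by $\|\nabla^2 \phi\|_\infty$.

Section \ref{prelim} contains reductions and standard estimates. In Section
\ref{potentials} we show that each squared distance is detected by a coordinate
function with bounded Hessian. In Section \ref{mass} we show that the gradients
at all of the points $\mu_x$ are controlled by the gradient at the single point
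$\sum_x \pi_x \mu_x$. This is the essential use of finite dimensionality.

In Section \ref{proof} we average the coordinate functions along the chain.
Their gradients now lie in one Hilbert space, so they decay exponentially,
while the Hessian bound persists. Functions with negligible gradient change by
$O(W_2^2)$ across an edge, and they define a pseudometric to which
(\ref{gamma}) applies. Theorem \ref{flake} is proved in Section
\ref{snowflakes}. Theorems \ref{tori} and \ref{dist} are proved in Section
\ref{flat}.

\section{Markov chains and cubes} \label{prelim}

For a function $f$ on $X$, write $Ef = \sum_x \pi_x f(x)$, and let $\|f\|_q$
be its norm in $L^q(\pi)$. Note that $\Gamma(A) \ge \frac12$. Indeed, if
$0 < \pi(B) \le \frac12$ then the pseudometric $\rho(x,y) = |1_B(x)-1_B(y)|$
has $\Av \rho \ge \pi(B)$ and $\Ed \rho \le 2\pi(B)$.

\begin{lemma} \label{reduce}
It suffices to prove (\ref{ineq}), with $C$ depending only on $n$, $p$ and
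$\delta$, under the following assumptions: $M = \R^n$, the exponent $p \ge 2$
is an integer, the measures $\mu_x$ have finite support, and $A$ has norm at
most $1-\delta \in (0,1)$ on the functions in $L^2(\pi)$ of mean zero.
\end{lemma}

\begin{proof}
Choose an integer $\ell > p$. By Assouad's theorem \cite{Assouad}, there is a
map $\iota : M \to \R^n$ with
\[
L^{-1} d(z,w)^{p/\ell} \le |\iota(z)-\iota(w)| \le L \, d(z,w)^{p/\ell},
\]
where $n$ and $L$ depend only on $p/\ell$ and the doubling constant. Then
$W_\ell(\iota_* \mu, \iota_* \mu')^\ell$ and $W_p(\mu,\mu')^p$ agree up to a
factor of $L^\ell$. Measures of finite support are dense in Wasserstein space.
Finally, replacing $A$ by $\frac12(I+A)$ makes the eigenvalues nonnegative and
halves the gap. It halves $\Ed W_p^p$ and doubles $\Gamma(A)$, so it does not
change (\ref{ineq}).
\end{proof}

These assumptions are in force until the end of the proof of (\ref{ineq}). The
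letters $C$ and $c$ denote positive constants that depend only on $n$, $p$ and
$\delta$, and that may change from line to line. Put
$\kappa = (1-\delta)^{1/p} < 1$.

\begin{lemma} \label{scalar}
If $\frac{p}{p-1} \le q \le 2p$ and $i \ge 0$ then for every $f : X \to \R$,
\begin{align}
\|A^i f - Ef\|_q & \le 2 \kappa^i \|f\|_q, \label{decay} \\
E |f - Ef|^q & \le C \Ed |f(x)-f(y)|^q . \label{poincare}
\end{align}
\end{lemma}

\begin{proof}
The operator $A^i - E$ has norm at most $(1-\delta)^i$ on $L^2$, and at most
$2$ on $L^1$ and $L^\infty$. The Riesz--Thorin theorem gives (\ref{decay}).
Since $f - Ef = \sum_{i \ge 0} (A^i - E)(f - Af)$, we get
$\|f-Ef\|_q \le C \|f - Af\|_q$. Jensen's inequality now gives
(\ref{poincare}).
\end{proof}

Inequality (\ref{poincare}) for expanders goes back to Matou\v{s}ek
\cite{Matousek}. We also need a Whitney decomposition; compare
\cite[Chapter VI]{Stein}. Dyadic cubes are taken to be half-open. For such a
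cube $Q$, let $s_Q$ be its side length, let $c_Q$ be its center and let $3Q$
be the concentric cube of side $3s_Q$.

\begin{lemma} \label{whitney}
Let $h : \R^n \to (0,\infty)$ be $1$-Lipschitz. There is a partition
${\mathcal W}(h)$ of $\R^n$ into dyadic cubes such that
\begin{equation} \label{comparable}
7 \diam Q \le h \le 23 \diam Q \quad \text{on } 3Q,
\end{equation}
and no point lies in more than $C$ of the cubes $3Q$. There is a smooth
partition of unity $\{\psi_Q\}_{Q \in {\mathcal W}(h)}$ with
$\supp \psi_Q \subset 3Q$ and $|\partial^\beta \psi_Q| \le C s_Q^{-|\beta|}$
for $|\beta| \le p$.
\end{lemma}

\begin{proof}
Take the maximal dyadic cubes $Q$ on which $h \ge 10 \diam Q$. Among the cubes
containing a given point, the small ones have this property and the large ones
do not. Hence the maximal cubes partition $\R^n$. The parent of such a $Q$ lies
in $3Q$ and contains a point where $h < 20 \diam Q$. This and the Lipschitz
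condition give (\ref{comparable}). Cubes whose triples meet therefore have
comparable sizes, which bounds the overlap. For the partition of unity, choose
rescaled copies of a bump function, equal to $1$ on $Q$ and supported in $3Q$,
and divide by their sum.
\end{proof}

\section{Smooth potentials} \label{potentials}

Let ${\mathcal A}$ be the set of smooth functions $\phi$ on $\R^n$ with
$|\partial^\beta \phi| \le 2$ whenever $|\beta| = p$. For such a function, put
\begin{equation} \label{omega}
\omega_\phi(z) = \max_{1 \le |\beta| < p} |\partial^\beta \phi(z)|^{1/(p-|\beta|)} .
\end{equation}
When $p=2$, this is comparable to $|\nabla \phi(z)|$. By Taylor's formula,
$|\phi(w)-\phi(z)|$ is at most
$C \sum_{j=1}^p \omega_\phi(z)^{p-j} |w-z|^j$. Hence
\begin{equation} \label{taylor}
|\phi(w) - \phi(z)| \le C \left( \omega_\phi(z)^{p-1} |w-z| + |w-z|^p \right).
\end{equation}
In the same way,
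$|\partial^\beta \phi(w)| \le C (\omega_\phi(z) + |w-z|)^{p-|\beta|}$ for
$1 \le |\beta| < p$, so
\begin{equation} \label{slow}
\omega_\phi(w) \le C \left( \omega_\phi(z) + |w-z| \right).
\end{equation}

The next proposition replaces a Kantorovich potential by a smooth function.

\begin{proposition} \label{smooth}
Let $\mu$ and $\nu$ be probability measures on $\R^n$ of finite support, and
put $W = W_p(\mu,\nu)$. There is a smooth function $\phi$ such that
$|\partial^\beta \phi| \le 1$ for $|\beta| = p$, and
\[
\int \phi \, d(\mu - \nu) \ge c \, W^p, \qquad
\int \omega_\phi^p \, d\nu \le C \, W^p .
\]
\end{proposition}

\begin{proof}
We can assume that $W>0$. Let $\sigma$ be an optimal coupling of $\nu$ and
$\mu$. By Kantorovich duality, there are functions $a$ on $\supp \nu$ and $b$
on $\supp \mu$ such that $b(w) - a(z) \le |z-w|^p$, with equality on
$\supp \sigma$. For $y \in \R^n$, put
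\[
u(y) = \min_{z \in \supp \nu} \left( a(z) + 2^p |y-z|^p \right), \qquad
r(y) = W + \min_{(z,w) \in \supp \sigma} \left( |y-z| + |z-w| \right).
\]
The function $r$ is positive and $1$-Lipschitz. If $(z,w) \in \supp \sigma$
then $r(z)$ and $r(w)$ are at most $W + 2|z-w|$. Thus
\begin{equation} \label{rint}
\int r^p \, d(\mu + \nu) \le C \, W^p .
\end{equation}

Since $|z-w|^p \le 2^{p-1}(|y-z|^p + |y-w|^p)$, for all $z \in \supp \nu$,
$w \in \supp \mu$ and $y \in \R^n$ we have
\begin{equation} \label{sandwich}
a(z) + 2^p |y-z|^p \ge b(w) + 2^{p-1} |y-z|^p - 2^{p-1} |y-w|^p .
\end{equation}
Taking $y=w$ shows that $u \ge b$ on $\supp \mu$. Clearly $u \le a$ on
$\supp \nu$. Therefore
\begin{equation} \label{detect}
\int u \, d(\mu-\nu) \ge \int b \, d\mu - \int a \, d\nu = W^p .
\end{equation}

We next bound the gradient of $u$. Given $y$, let $z$ attain the minimum that
defines $u(y)$, and let $(z_0,w_0)$ attain the one that defines $r(y)$. Both
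$z_0$ and $w_0$ are within $r(y)$ of $y$, and $a(z_0) \le b(w_0)$. Using
(\ref{sandwich}) with $w = w_0$, we obtain
\[
b(w_0) + 2^{p-1} |y-z|^p - 2^{p-1} r(y)^p \le u(y) \le b(w_0) + 2^p r(y)^p .
\]
So $|y-z|^p \le 3 r(y)^p$. As $u$ is a minimum of finitely many $C^1$
functions, it is locally Lipschitz, and $|\nabla u| \le C r^{p-1}$ almost
everywhere.

For $\epsilon \in (0,1]$, apply Lemma \ref{whitney} to $h = \epsilon r$ and put
$\phi_0 = \sum_Q u(c_Q) \psi_Q$. By (\ref{comparable}), if $y \in 3Q$ then
$|u(c_Q) - u(y)| \le C \epsilon \, r(y)^p$. Hence
$|\phi_0 - u| \le C \epsilon \, r^p$. Also, for $1 \le |\beta| \le p$,
\[
|\partial^\beta \phi_0(y)| =
\Big| \sum_Q (u(c_Q) - u(y)) \, \partial^\beta \psi_Q(y) \Big|
\le C \epsilon^{1-|\beta|} r(y)^{p-|\beta|} .
\]
By (\ref{rint}) and (\ref{detect}), we can fix $\epsilon$, depending only on
$n$ and $p$, so that $\int \phi_0 \, d(\mu-\nu) \ge \frac12 W^p$. For a small
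constant $c$, the function $\phi = c \phi_0$ then satisfies
$|\partial^\beta \phi| \le r^{p-|\beta|}$ for $1 \le |\beta| \le p$. In
particular $\omega_\phi \le r$, and (\ref{rint}) completes the proof.
\end{proof}

\begin{remark}
It is well known that $W_2$ can be compared with a weighted negative Sobolev
norm when the densities are comparable; see \cite{Peyre}. We have no such
control here. The bound on the top derivatives of $\phi$ takes its place.
\end{remark}

\section{Comparison with the mean measure} \label{mass}

Fix the family $\{\mu_x\}_{x \in X}$ and write
\[
\nu = \sum_x \pi_x \mu_x, \qquad W_{xy} = W_p(\mu_x,\mu_y), \qquad
{\mathcal E} = \Ed W_{xy}^p .
\]
The density of $\mu_x$ with respect to $\nu$ can be very large. Nevertheless,
powers of Lipschitz functions see $\mu_x$ as being dominated by a multiple of
$\nu$, up to an error that does not depend on the function.

\begin{proposition} \label{dominate}
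There is a function $e : X \to [0,\infty)$ with $Ee \le C {\mathcal E}$ such
that for every $x \in X$ and every $1$-Lipschitz function
$h : \R^n \to [0,\infty)$,
\[
\int h^p \, d\mu_x \le C \int h^p \, d\nu + e(x) .
\]
\end{proposition}

\begin{proof}
For each dyadic cube $Q$, put $\chi_Q = \max(0, 1 - \dist(\cdot,Q)/s_Q)$. Then
$1_Q \le \chi_Q \le 1_{3Q}$. Define a function on $X$ by
\[
f_Q(x) = \left( \int \chi_Q^{2p} \, d\mu_x \right)^{1/2p} .
\]
If $\sigma_{xy}$ is an optimal coupling of $\mu_x$ and $\mu_y$ then Minkowski's
inequality gives
\[
|f_Q(x) - f_Q(y)|^{2p} \le \int |\chi_Q(z) - \chi_Q(w)|^{2p} \, d\sigma_{xy}(z,w) .
\]
For each side length, a point lies in $3^n$ of the cubes $3Q$. Summing over all
dyadic cubes, of all sizes, we find that
\[
\sum_Q s_Q^p \, |\chi_Q(z) - \chi_Q(w)|^{2p}
\le 2 \cdot 3^n \sum_{j \in \Z} 2^{jp} \min \left( 1, 2^{-j} |z-w| \right)^{2p}
\le C |z-w|^p .
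\]
(The exponent $2p$ was chosen to make this series converge.) Thus
\[
\sum_Q s_Q^p \, |f_Q(x) - f_Q(y)|^{2p} \le C \, W_{xy}^p .
\]
Applying (\ref{poincare}) with $q = 2p$ to each $f_Q$ shows that the function
\[
e_0(x) = \sum_Q s_Q^p \, |f_Q(x) - E f_Q|^{2p}
\]
satisfies $E e_0 \le C {\mathcal E}$. Moreover,
$(E f_Q)^{2p} \le E (f_Q^{2p}) \le \nu(3Q)$, so
\begin{equation} \label{cube}
\mu_x(Q) \le f_Q(x)^{2p} \le 2^{2p-1} \left( \nu(3Q) + |f_Q(x) - E f_Q|^{2p} \right).
\end{equation}

Now let $h$ be given. By adding a constant that tends to zero, we can assume
that $h>0$. From Lemma \ref{whitney} and (\ref{cube}),
\begin{align*}
\int h^p \, d\mu_x & \le C \sum_{Q \in {\mathcal W}(h)} s_Q^p \, \mu_x(Q)
\le C \sum_{Q \in {\mathcal W}(h)} s_Q^p \, \nu(3Q) + C e_0(x) \\
& \le C \int h^p \, d\nu + C e_0(x) .
\end{align*}
We take $e$ to be the last term.
\end{proof}

For $\phi \in {\mathcal A}$, put
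\[
S(\phi) = \left( \int \omega_\phi^p \, d\nu \right)^{1/p} .
\]
When $p=2$, this is comparable to the norm of the gradient of $F_\phi$ at
$\nu$, in Otto's metric.

\begin{corollary} \label{increments}
For $\phi \in {\mathcal A}$ and $x,y \in X$,
\begin{align}
\left| \int \phi \, d(\mu_x - \mu_y) \right| & \le
C \left( S(\phi)^{p-1} W_{xy} + W_{xy}^p + e(x) \right), \label{edge} \\
\left| \int \phi \, d(\mu_x - \nu) \right| & \le
C \left( S(\phi)^p + W_p(\mu_x,\nu)^p \right). \label{center}
\end{align}
\end{corollary}

\begin{proof}
The function $h(z) = \inf_w (\omega_\phi(w) + |z-w|)$ is $1$-Lipschitz. By
(\ref{slow}), it satisfies $h \le \omega_\phi \le C h$. So Proposition
\ref{dominate} gives
\[
\int \omega_\phi^p \, d\mu_x \le C \left( S(\phi)^p + e(x) \right).
\]
Integrate (\ref{taylor}) against $\sigma_{xy}$. By H\"older's inequality, the
left-hand side of (\ref{edge}) is at most
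\[
C \left( S(\phi)^p + e(x) \right)^{(p-1)/p} W_{xy} + C \, W_{xy}^p .
\]
Since $e(x)^{(p-1)/p} W_{xy} \le e(x) + W_{xy}^p$, this proves (\ref{edge}).
For (\ref{center}), integrate (\ref{taylor}) against an optimal coupling in
which $z$ has law $\nu$ and $w$ has law $\mu_x$, and use Young's inequality.
\end{proof}

\section{The spectral gap inequality} \label{proof}

We now prove (\ref{ineq}). If ${\mathcal E} = 0$ then $\mu_x$ is independent of
$x$, since the chain is irreducible. Otherwise, we dilate $\R^n$ so that
${\mathcal E} = 1$. Put
\[
g(x) = W_p(\mu_x,\nu), \qquad R = \|g\|_p .
\]
By the triangle inequality, $\Av W_{xy}^p \le 2^p R^p$. Our task is therefore
to show that $R^p \le C \, \Gamma(A)$.

For each $x$, let $\phi_x$ be the function that Proposition \ref{smooth}
associates to $\mu_x$ and $\nu$. For $i \ge 0$, put
\[
\phi^i_x = \sum_y \left( (A^i)_{xy} - \pi_y \right) \phi_y, \qquad
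J_i = \sum_x \pi_x \int \phi^i_x \, d\mu_x .
\]
Each $\phi^i_x$ belongs to ${\mathcal A}$. As $\sum_x \pi_x \phi^i_x = 0$, we
also have $J_i = \sum_x \pi_x \int \phi^i_x \, d(\mu_x - \nu)$. As
$\sum_x \pi_x (\mu_x - \nu) = 0$, it follows that
\begin{equation} \label{start}
J_0 = \sum_x \pi_x \int \phi_x \, d(\mu_x - \nu) \ge c \, R^p .
\end{equation}

\begin{lemma} \label{gradients}
There is a constant $C_0$, depending only on $n$ and $p$, such that
$E \, S(\phi^i_x)^p \le C_0 \kappa^i R^p$ for all $i \ge 0$.
\end{lemma}

\begin{proof}
For $1 \le |\beta| < p$, put $q_\beta = p/(p-|\beta|)$, which lies in
$[\frac{p}{p-1},p]$. The function $\omega_\phi^p$ is the maximum of the
functions $|\partial^\beta \phi|^{q_\beta}$. For fixed $z$ and $\beta$, apply
(\ref{decay}) to $x \mapsto \partial^\beta \phi_x(z)$. This gives
\[
E \, |\partial^\beta \phi^i_x(z)|^{q_\beta}
\le 2^p \kappa^i \, E \, |\partial^\beta \phi_x(z)|^{q_\beta}
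\le 2^p \kappa^i \, E \, \omega_{\phi_x}(z)^p .
\]
Sum over $\beta$, integrate against $\nu$, and use
$S(\phi_x)^p \le C g(x)^p$.
\end{proof}

\begin{lemma} \label{telescope}
For all $t \ge 0$, we have $J_0 - J_t \le C (R^{p-1} + t)$.
\end{lemma}

\begin{proof}
We have $\phi^{i+1}_x = \sum_y A_{xy} \phi^i_y$. By reversibility,
\[
J_{i+1} = \sum_{x,y} \pi_x A_{xy} \int \phi^i_y \, d\mu_x
= \sum_{x,y} \pi_x A_{xy} \int \phi^i_x \, d\mu_y .
\]
Using (\ref{edge}), H\"older's inequality and Lemma \ref{gradients}, we get
\begin{align*}
J_i - J_{i+1} & = \Ed \int \phi^i_x \, d(\mu_x - \mu_y) \\
& \le C \left( E \, S(\phi^i_x)^p \right)^{(p-1)/p} {\mathcal E}^{1/p}
+ C {\mathcal E} + C \, Ee
\le C \left( \kappa^{i(p-1)/p} R^{p-1} + 1 \right).
\end{align*}
Now sum over $0 \le i < t$.
\end{proof}

\begin{lemma} \label{finish}
Let $0 < \eta < 1$. If $E \, S(\phi^t_x)^p \le \eta$ then
$J_t \le C (\Gamma(A) + \eta R^p)$, with $C$ independent of $\eta$ and $t$.
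\end{lemma}

\begin{proof}
Define
\[
\rho(x,y) = \sup \left\{ \left| \int \phi \, d(\mu_x - \mu_y) \right| \: : \:
\phi \in {\mathcal A}, \ S(\phi) \le 1 \right\}.
\]
This is a pseudometric on $X$. By (\ref{edge}), it is finite and satisfies
$\Ed \rho \le C$. Hence $\Av \rho \le C \, \Gamma(A)$.

Let $B$ be the set of $x$ with $S(\phi^t_x) > 1$, so that $\pi(B) \le \eta$. If
$x \notin B$ then
\[
\int \phi^t_x \, d(\mu_x - \nu) = \sum_y \pi_y \int \phi^t_x \, d(\mu_x - \mu_y)
\le \sum_y \pi_y \, \rho(x,y) .
\]
These points contribute at most $\Av \rho$ to $J_t$. By (\ref{center}), the
points of $B$ contribute at most $C (\eta + E(g^p 1_B))$. Since
$|g(x) - g(y)| \le W_{xy}$, inequality (\ref{poincare}) gives
$E|g - Eg|^p \le C$. As $Eg \le R$, we obtain
\[
E (g^p 1_B) \le 2^{p-1} \left( E |g - Eg|^p + \pi(B) R^p \right)
\le C (1 + \eta R^p) .
\]
The lemma follows, because $\Gamma(A) \ge \frac12$.
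\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $\eta$, let $t$ be the least nonnegative integer with
$C_0 \kappa^t R^p \le \eta$. Combining (\ref{start}) with the three lemmas
gives
\[
c \, R^p \le C \left( R^{p-1} + t + \Gamma(A) + \eta R^p \right).
\]
Fix $\eta$ so that $C \eta \le c/2$. Then $t \le C \log (2+R)$, and
\[
R^p \le C \left( R^{p-1} + \log(2+R) + \Gamma(A) \right).
\]
As $\Gamma(A) \ge \frac12$, this implies that $R^p \le C \, \Gamma(A)$, which
proves (\ref{ineq}).

Now let $M$ be a Riemannian manifold of dimension at least three. Equation
(\ref{snow}) remains true with $M$ in place of $\R^3$. To see this, approximate
the measures in an embedding by ones of finite support, dilate them into a
small ball, and carry them to $M$ by normal coordinates. Consequently, if
(\ref{ineq}) holds with a number $\gamma$ in place of $C \, \Gamma(A)$, then
$\Av \rho \le \gamma \Ed \rho$ for every metric $\rho$ on $X$. Every
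pseudometric is a limit of metrics, so $\gamma \ge \Gamma(A)$.
\end{proof}

\begin{remark}
The spectral gap is needed. For the simple random walk on a cycle of length
$N$, the number $\Gamma(A)$ has order $N$. Dirac masses at the vertices of a
regular $N$-gon make the ratio of the two averages in (\ref{ineq}) of order
$N^p$. Theorem \ref{tori} shows that the constant must also depend on the
dimension of $M$.
\end{remark}

\section{Snowflakes} \label{snowflakes}

From now on $p>1$ is real, and constants may depend on $M$ and $p$. If $M$ is a
Riemannian manifold of dimension at least three, then (\ref{snow}) gives an
upper bound for any finite connected graph $X$. Indeed, for
$\frac1p \le \alpha \le 1$ we have
$d_X^{1/p} \le d_X^\alpha \le (\diam X)^{\alpha - 1/p} d_X^{1/p}$, so
\begin{equation} \label{upper}
c_{P_p(M)}(X,d_X^\alpha) \le (\diam X)^{\alpha - \frac1p} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{flake}]
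Let $A$ be the simple random walk on $X$, with $\pi$ uniform. By hypothesis its
gap is at least some $\delta > 0$, independent of $N$. Every entry of
$(\frac12(I+A))^t$ is within $(1-\delta/2)^t$ of $1/N$. So for some
$t \le C \log N$, every entry is at least $1/(2N)$. In particular,
$\diam X \le t$. For any pseudometric $\rho$, one step of the chain
$\frac12(I+A)$ has mean length $\frac12 \Ed \rho$. The triangle inequality then
gives $\Av \rho \le t \Ed \rho$. Thus $\Gamma(A) \le C \log N$.

Suppose that $s \, d_X(x,y)^\alpha \le W_p(\mu_x,\mu_y) \le Ds \, d_X(x,y)^\alpha$
for all $x,y$. Since the degree is $3$, at least half of the pairs of vertices
are at distance at least $c \log N$. Theorem \ref{main} gives
\[
c \, (\log N)^{\alpha p} \le C D^p \log N,
\]
which is the lower bound. The upper bound is (\ref{upper}).
\end{proof}

Together with (\ref{snow}), this shows that if $1 < q < p$ then $P_q(\R^3)$ has
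no bi-Lipschitz embedding into $P_p(M)$ for any doubling $M$.

\section{Flat tori} \label{flat}

To use Theorem \ref{main} to full effect, we want a chain with a spectral gap
in which a flow can be routed much faster than the random walk mixes. On a flat
torus, this is the difference between straight lines and diffusion. The gap
will come from a lattice whose dual has no short vectors. Such lattices were
used in \cite{KN,HR} to obstruct embeddings into $L^1$ and Hilbert space.

Let $m > 100$ be a prime and put $k = m^2$. We represent elements of $\Z_m^k$
by integer vectors with entries in $(-m/2,m/2)$, and write $|\cdot|$ for the
Euclidean norm.

\begin{lemma} \label{code}
There is a subgroup $H \subset \Z_m^k$, with $|H| \le 6^k$, such that every
nonzero $a \in \Z_m^k$ that is orthogonal to $H$ modulo $m$ has $|a| > m$.
\end{lemma}

\begin{proof}
The number of $a \in \Z^k$ with $|a|^2 \le k$ is at most
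$e^k (\sum_{j \in \Z} e^{-j^2})^k < 5^k$. Let $\ell$ be the least integer with
$m^\ell \ge 5^k$, and let $H$ be generated by $\ell$ independent uniform
elements of $\Z_m^k$. A fixed nonzero $a$ is orthogonal to $H$ with probability
$m^{-\ell}$. So for some outcome, no nonzero $a$ with $|a| \le m$ is orthogonal
to $H$. Finally, $|H| \le m^\ell \le m 5^k \le 6^k$.
\end{proof}

Let $\Lambda \subset \Z^k$ be the preimage of $H$. Put
\[
T = \R^k/\Lambda, \qquad G = \Z^k/\Lambda = \Z_m^k/H \subset T .
\]
Give $T$ its flat metric $d_T$. Give $G$ the word metric $d_G$ of the standard
generators, and the uniform measure $\pi$. With $N = |G|$, we have
$(m/6)^k \le N \le m^k$. Therefore
\begin{equation} \label{size}
c \, \frac{\log N}{\log \log N} \le m^2 \le C \, \frac{\log N}{\log \log N} .
\end{equation}

\begin{lemma} \label{far}
We have $\diam (G,d_G) \le m^3$. At least half of the pairs
$(x,y) \in G \times G$ satisfy $d_G(x,y) \ge m^3/100$ and
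$d_T(x,y) \ge m^2/100$.
\end{lemma}

\begin{proof}
The diameter is at most $km = m^3$. Put $s = m/100$. The number of
$v \in \Z^k$ with $\sum_i |v_i| \le sk$ is at most
\[
e^k \Big( \sum_{j \in \Z} e^{-|j|/s} \Big)^k \le \left( e(1+2s) \right)^k
\le (m/12)^k \le N/2 .
\]
This gives the claim for $d_G$. By the Cauchy--Schwarz inequality,
$d_T \ge d_G/\sqrt{k} = d_G/m$ on $G$.
\end{proof}

Put $\theta = (m^2-1)/(4m^2) \in [\frac15,\frac14]$. Let
$\xi \in \{-1,0,1\}^k$ be a random vector whose coordinates are independent and
symmetric, each being nonzero with probability $\theta$. Let $A$ be the
reversible chain on $G$ that moves from $x$ to $x + \xi$.

\begin{lemma} \label{chain}
The spectral gap of $A$ is at least $\frac12$, and $\Gamma(A) \le m$.
\end{lemma}

\begin{proof}
The eigenfunctions of $A$ are the characters of $G$, which are indexed by the
vectors $a$ orthogonal to $H$. Since $1 - \cos(2\pi u) \ge 8u^2$ for
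$|u| \le \frac12$, the eigenvalue of a nonzero $a$ is
\[
\prod_{i=1}^k \left( 1 - \theta \left( 1 - \cos \frac{2\pi a_i}{m} \right) \right)
\le e^{-8\theta |a|^2/m^2} \le e^{-8/5} < \frac12 .
\]

Let $U_1,\ldots,U_k$ be independent and uniform on the integers in
$(-m/2,m/2)$. The mean of $|U_i|$ is $(m^2-1)/(4m) = \theta m$. Independently
for each $i$, choose a uniformly random subset of $\{1,\ldots,m\}$ of size
$|U_i|$. Let $\xi^j_i$ be the sign of $U_i$ if $j$ lies in this subset, and
zero otherwise. Each vector $\xi^j$ has the law of $\xi$, and
$\xi^1 + \cdots + \xi^m = U$ is uniform modulo $m$.

Let $x_0$ be uniform in $G$ and independent of these choices, and put
$x_j = x_{j-1} + \xi^j$. Then $x_{j-1}$ is uniform and independent of $\xi^j$,
so each pair $(x_{j-1},x_j)$ is distributed as an edge of the chain. The
endpoints $x_0$ and $x_m$ are independent and uniform. Averaging the triangle
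inequality along this path gives $\Av \rho \le m \Ed \rho$ for every
pseudometric $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}]
Suppose that $s \, d_T(x,y) \le W_p(\mu_x,\mu_y) \le Ds \, d_T(x,y)$ for all
$x,y \in G$. As $|\xi| \le m$, we have $\Ed W_p^p \le (Dsm)^p$. By Lemma
\ref{far}, $\Av W_p^p \ge c \, (sm^2)^p$. Theorem \ref{main} and Lemma
\ref{chain} now give $m^{2p} \le C m \, (Dm)^p$. Hence
\[
D \ge c \, m^{1-\frac1p} = c \, k^{\frac12(1-\frac1p)} .
\]

For the last assertion, consider the covering $\R^k/m\Z^k \to T$, and send each
point of $T$ to the uniform measure on its fiber. Any two fibers differ by a
translation whose length is the distance between them. So this is an isometric
embedding of $T$ in $P_p(\R^k/m\Z^k)$. The product of circles $\R^k/m\Z^k$
embeds in $\R^{2k}$ with distortion at most $\pi/2$. Thus $T$ embeds in
$P_p(\R^{2k})$ with distortion at most $\pi/2$, and the assertion follows.
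\end{proof}

The proof of Theorem \ref{dist} combines Theorem \ref{main} with the Markov
type of Wasserstein space. The following lemma is known \cite{ANN,Zolotov}; we
include the short proof.

\begin{lemma} \label{markov}
Let $1 < p \le 2$. Let $(Y_t)$ be a stationary reversible Markov chain on a
finite set $Y$, and let $\Psi : Y \to P_p(\R^n)$ be any map. Then for all
integers $t \ge 0$,
\[
{\mathbb E} \, W_p(\Psi(Y_0),\Psi(Y_t))^p \le
t \, {\mathbb E} \, W_p(\Psi(Y_0),\Psi(Y_1))^p .
\]
\end{lemma}

\begin{proof}
We can assume that the measures have finite support. Choose optimal couplings
$\sigma_{yy'}$ of $\Psi(y)$ and $\Psi(y')$ so that $\sigma_{y'y}$ is the
transpose of $\sigma_{yy'}$. Let $Z_0$ have conditional law $\Psi(Y_0)$. Obtain
$Z_{j+1}$ from $Z_j$ by using the conditional law of
$\sigma_{Y_j Y_{j+1}}$ given its first coordinate. Then $(Y_j,Z_j)$ is a
stationary reversible chain. Given $Y_0,\ldots,Y_t$, the pair $(Z_0,Z_t)$
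couples $\Psi(Y_0)$ and $\Psi(Y_t)$. So it is enough to show that
${\mathbb E} |Z_0-Z_t|^p \le t \, {\mathbb E} |Z_0-Z_1|^p$.

By Schoenberg's theorem \cite{Schoenberg}, $|z-w|^p = \|f(z)-f(w)\|^2$ for some
map $f$ from $\R^n$ to a Hilbert space. Expand $f$ in eigenfunctions of the
lifted chain, and use $1 - \lambda^t \le t(1-\lambda)$ for
$|\lambda| \le 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dist}]
A compact Riemannian manifold has a bi-Lipschitz embedding in some $\R^n$, so
for the lower bound we can take $M = \R^n$. Suppose that
$s \, d_G(x,y) \le W_p(\mu_x,\mu_y) \le Ds \, d_G(x,y)$ for all $x,y \in G$.

Fix $x \in G$. Let $(Y_t)$ be the stationary chain on $\{0,1\}^k \subset \Z^k$
that changes one uniformly chosen coordinate at each step, and put
$\Psi(y) = \mu_{x+y}$. One step moves $\Psi$ by at most $Ds$. Define
$\tau \in (0,1)$ by $\frac12(1-e^{-2\tau}) = \theta$, and let $t$ be an
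independent Poisson variable of mean $k\tau$. By time $t$, the coordinates have
been changed independently, each an odd number of times with probability
$\theta$. As $Y_0$ is uniform, $Y_t - Y_0$ has the law of $\xi$. Lemma
\ref{markov} gives
\[
{\mathbb E} \, W_p(\mu_{x+Y_0},\mu_{x+Y_t})^p \le k\tau (Ds)^p \le m^2 (Ds)^p .
\]
Averaging over $x \in G$, we obtain $\Ed W_p^p \le m^2 (Ds)^p$ for the chain
$A$.

On the other hand, $\Av W_p^p \ge c \, (sm^3)^p$ by Lemma \ref{far}. Theorem
\ref{main} and Lemma \ref{chain} give $m^{3p} \le C m^3 D^p$, so
\[
D \ge c \, m^{3(1-\frac1p)} .
\]
In view of (\ref{size}), this is the stated lower bound. If $\dim M \ge 3$ then
(\ref{upper}) and Lemma \ref{far} give the matching upper bound
$c_{P_p(M)}(G) \le m^{3(1-1/p)}$.
\end{proof}

\begin{remark}
In the situation of Theorem \ref{dist}, Lemma \ref{markov} extends Theorem
\ref{main} to chains with a small gap $\delta > 0$. Put
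$t = \lceil 2/\delta \rceil$ and $A' = (\frac12(I+A))^t$. The gap of $A'$ is at
least $1 - e^{-1}$, so
\[
\Av W_p(\mu_x,\mu_y)^p \le C \, t \, \Gamma(A') \, \Ed W_p(\mu_x,\mu_y)^p ,
\]
where $\Ed$ refers to $A$, and $C$ depends only on $M$ and $p$. We do not know
whether this is sharp for every chain.
\end{remark}

\end{document}
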